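\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\gm}{\gamma}
\newcommand{\Gm}{\Gamma}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\dl}{\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tp}{\mathsf T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\im}{Im}
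\DeclareMathOperator{\re}{Re}

\title[Localization below spectral dimension two]
{Anderson localization on graphs\\ of spectral dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the Sierpinski carpet graph, and on every doubling graph of spectral
dimension less than two, we prove that the Anderson model with a generic bounded
single-site density is dynamically localized at all energies and all disorder
strengths. The densities covered include the Cauchy density and all its
convolutions. For these, we also show that no recurrent graph of bounded degree
carries absolutely continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction}
The scaling theory of localization~\cite{AALR} predicts that an arbitrarily weak
random potential localizes all quantum states unless the classical conductance
of the medium grows with its size. On a fractal graph, the conductance at scale
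$r$ is of order $r^{\alpha-\beta}$, where $\alpha$ is the volume exponent and
$\beta$ is the walk dimension. Complete localization is therefore expected when
the spectral dimension $2\alpha/\beta$ is at most two. This prediction goes back
to Rammal and Toulouse~\cite{RT} and was recently restated by Shou, Wang, and
Zhang~\cite{SWZ2}.

Published results on such graphs concern large disorder~\cite{AM,Ta} or the
bottom of the spectrum~\cite{SWZ1,SWZ2}. On the line and on strips, all energies
are reached through Furstenberg's theory of products of random
matrices~\cite{BL}, but an infinitely ramified graph such as the Sierpinski
carpet has no transfer matrices of bounded size. For uniformly distributed
potentials on Euclidean lattices, two recent preprints establish pure point
spectrum at every disorder on $\Z^2$~\cite{OA1} and absolutely continuous
spectrum at weak disorder in higher dimensions~\cite{OA2}.\footnote{I know these
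two preprints only through their abstracts. Nothing from them is used here, and
I make no claim about how far the methods overlap.}

Here we prove the prediction on all graphs with $\alpha<\beta$, for a dense
$G_\dl$ set of single-site densities that contains every convolution with a
Cauchy law (Theorem~\ref{th:main}). The conclusion is exponential dynamical
localization at all energies and all coupling constants. For Cauchy convolutions
we also exclude absolutely continuous spectrum on every recurrent graph of
bounded degree (Theorem~\ref{th:rec}). We do not obtain localization for every
density, nor in the borderline case $\alpha=\beta$.

The proof has a parallel in Hino's work on energy measures~\cite{Hi}. He
writes the quantity of interest through a Gram determinant $|z_1\wedge z_2|^2$,
and shows that a matrix-valued martingale, together with a rank-one property of
the Dirichlet form, can take the place of Furstenberg's theorem. We write the
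quantum conductance through the second exterior power of a Gram matrix, and
evaluate it along a martingale of Green matrices. In our case it is the
increments of the martingale, rather than its limit, that have rank one. Each
increment contributes minus a square, and as a result the mean conductance is
dominated by the Dirichlet form of the graph.

Section~2 fixes the setting, recalls the tools of the fractional moment method,
and states the conjecture. The theorems are proved in Section~3, and Section~4
comments on their scope.

\section{Framework and preliminaries}
Let $X$ be the vertex set of an infinite connected graph whose degrees are at
most $\Delta$. We write $x\sim y$ for adjacent vertices. Let $d$ be an
integer-valued metric on $X$ with $d(x,y)=1$ whenever $x\sim y$; the graph
distance is one choice. Put $B(x,r)=\{y\in X\mid d(x,y)\le r\}$. The Dirichlet
form of the graph is
\[
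\cE(\theta)=\frac12\sum_{x,y\in X,\ x\sim y}(\theta(x)-\theta(y))^2,
\qquad\theta\colon X\to\R .
\]
The graph is recurrent if and only if, for each $o\in X$, there are finitely
supported functions $\theta$ with $\theta(o)=1$ and $\cE(\theta)$ arbitrarily
small. For an integer $r\ge1$, let
\[
\Cp(x,r)=\inf\{\cE(\theta)\mid \theta=1\text{ on }B(x,r),\
\theta(y)=0\text{ if }d(x,y)\ge2r\}.
\]
Localization will be proved under two conditions.
\begin{itemize}
\item[(A1)] There is $N$ such that, for all $x\in X$ and all integers $r\ge0$,
the ball $B(x,2r+1)$ is covered by at most $N$ balls of radius $r$ with centers
in $B(x,2r+1)$.
\item[(A2)] $\inf_{r\ge1}\sup_{x\in X}\Cp(x,r)=0$.
\end{itemize}
Under the doubling condition (A1), the function $b(r)=\sup_x\#B(x,r)$ satisfies
$b(2^k-1)\le N^k$, so it grows at most polynomially.

\begin{example}\label{ex:exponents}
We say that $X$ has exponents $(\alpha,\beta)$, and spectral dimension
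$2\alpha/\beta$, if $\#B(x,r)\asymp r^\alpha$ and
$\Cp(x,r)\asymp r^{\alpha-\beta}$ uniformly in $x$ and $r\ge1$. These estimates
hold when the random walk has sub-Gaussian heat kernel bounds with volume
exponent $\alpha$ and walk dimension $\beta$ (see~\cite{GT}), as it does on
generalized Sierpinski carpet graphs~\cite{BB}. For a graph with exponents
$(\alpha,\beta)$, (A1) always holds, and (A2) holds exactly when $\alpha<\beta$.
\end{example}

\begin{example}\label{ex:carpet}
For the standard Sierpinski carpet the conditions can be checked by hand. Let
$X$ consist of the points $(k,l)\in\Z_+^2$ such that the ternary expansions of
$k$ and $l$ never have the digit $1$ in the same place. Join nearest neighbors,
and let $d$ be the $\ell^\infty$ distance. Then (A1) holds with $N=16$.

Let $r=3^n$, and put $m(k)=2^j3^{n-j}$, where $j$ is the number of ones among
the last $n$ ternary digits of $k$. Tile $\Z_+^2$ by squares of side $r$. In
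each tile, the column with abscissa $k$ has at most $m(k)$ vertices. Moreover,
$\sum_{k=0}^{r-1}m(k)^{-1}=(7/6)^n$. Choose $\varphi$ with
$\varphi(k+1)-\varphi(k)=(6/7)^n/m(k)$, so that $\varphi(k+r)-\varphi(k)=1$.
For $x=(k_0,l_0)$, the function
\[
\theta(k,l)=\min\Bigl\{1,\bigl(2-\max\{|\varphi(k)-\varphi(k_0)|,
|\varphi(l)-\varphi(l_0)|\}\bigr)_+\Bigr\}
\]
is admissible for $\Cp(x,r)$. The horizontal edges whose left ends lie in a
given tile contribute at most $(6/7)^n$ to $\cE(\theta)$, and similarly for the
vertical edges. At most $25$ tiles contribute. Hence $\Cp(x,3^n)\le50(6/7)^n$,
which gives (A2).
\end{example}

Next we define the operator. Let $T=(T_{xy})$ be a real symmetric matrix with
$|T_{xy}|\le1$, and with $T_{xy}=0$ unless $x\sim y$. Let $U\colon X\to\R$ be
arbitrary, and let $\{V_x\}_{x\in X}$ be independent random variables with a
common density $\rho$. The Anderson model with coupling constant $\lm>0$ is the
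self-adjoint operator
\[
H=T+U+\lm V\quad\text{on }\ell^2(X).
\]
The graph Laplacian is one choice of $T+U$. For $\Lm\subset X$, the restrictions
to $\ell^2(\Lm)$ are denoted by $T_\Lm$ and $H_\Lm$. We put
\[
G_\Lm(x,y;z)=\la\dl_x,(H_\Lm-z)^{-1}\dl_y\ra,\qquad
\mu^\Lm_{xy}(I)=\la\dl_x,\one_I(H_\Lm)\dl_y\ra .
\]
The finitely supported functions form a core for $H$, so $H_\Lm\to H$ in the
strong resolvent sense as $\Lm\uparrow X$.

For $M>0$, let $\cD_M$ be the set of probability densities bounded by $M$. It is
complete for the $L^1$ distance. A standard Cauchy variable has density
$\pi^{-1}(1+v^2)^{-1}$. We call $\rho$ a \emph{Cauchy convolution} if it is the
density of $W+\varepsilon\xi$, where $\varepsilon>0$, $\xi$ is standard Cauchy,
and $W$ is any real random variable independent of $\xi$. The case $W=0$ is
Lloyd's model~\cite{Ll}. Since the Poisson kernel is an approximate identity,
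the Cauchy convolutions that belong to $\cD_M$ are dense in $\cD_M$.

\begin{definition}
The operator $H$ is \emph{completely localized} if there is $m>0$ such that, for
every bounded open interval $I$ and some $C_I<\infty$,
\begin{equation}\label{eq:loc}
\E\,|\mu^X_{xy}|(I)\le C_I\,e^{-m\,d(x,y)},\qquad x,y\in X.
\end{equation}
\end{definition}
The total variation $|\mu^X_{xy}|(I)$ dominates
$\sup_t|\la\dl_x,e^{-itH}\one_I(H)\dl_y\ra|$, so \eqref{eq:loc} is exponential
dynamical localization. Under (A1) it also implies that, almost surely,
$\ell^2(X)$ has an orthonormal basis of exponentially decaying eigenfunctions of
$H$. Indeed, $\sum_xe^{m\,d(x,y)/2}|\mu^X_{xy}|(I)$ is then almost surely
finite. Thus the orbit of $\one_I(H)\dl_y$ under $e^{-itH}$ is relatively
compact, and this vector lies in the pure point subspace. The vectors
$\one_{\{E\}}(H)\dl_y$ decay exponentially and span the eigenspaces.

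We quote two standard bounds.
\begin{lem}[see {\cite{AM,SW}} and {\cite[Chapters~5 and 8]{AW}}]\label{lem:apriori}
Let $\rho\in\cD_M$, let $\Lm$ be finite, and let $x,y\in\Lm$.
\begin{enumerate}
\item For $0<s<1$ there is $C_s$, depending only on $s$, such that for $\im z>0$,
\[
\E\bigl[\,|G_\Lm(x,y;z)|^s\bigm|V_u,\ u\ne x,y\bigr]\le C_s(M/\lm)^s .
\]
\item For every Borel set $I$,
$\E[\mu^\Lm_{xx}(I)\mid V_u,\ u\ne x]\le(M/\lm)|I|$.
\end{enumerate}
\end{lem}
For an integer $L\ge1$, let $a_L(\rho,\lm)$ be the supremum of
$\E|G_\Lm(x,y;z)|^{1/6}$ over all $U$, all $z$ with $\im z>0$, and all
$x,y\in\Lm\subset B(x,L)$ with $d(x,y)=L$. The next lemma is a version of the
finite-volume criterion of Aizenman, Schenker, Friedrich, and Hundertmark. We
include a proof because $\rho$ need not have any moments.
\begin{lem}[cf.~{\cite{ASFH}}]\label{lem:criterion}
Assume \textup{(A1)} and let $\rho\in\cD_M$. If
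\begin{equation}\label{eq:q}
q_L(\rho,\lm):=C_{1/6}(M/\lm)^{1/6}\Delta^2\,b(L+1)^2\,a_L(\rho,\lm)<1
\end{equation}
for some $L\ge1$, then $H$ is completely localized.
\end{lem}
\begin{proof}
Let $\Lm$ be finite and let $x,y\in\Lm$ satisfy $d(x,y)\ge L+2$. Put
$\Lm'=\Lm\cap B(x,L)$ and $\Lm''=\Lm\setminus B(x,L+1)$. Two applications of the
resolvent identity give
\[
G_\Lm(x,y;z)=\sum G_{\Lm'}(x,u;z)\,T_{uu'}\,G_\Lm(u',v;z)\,T_{vv'}\,
G_{\Lm''}(v',y;z),
\]
where $u,u',v,v'\in\Lm$ are at distances $L$, $L+1$, $L+1$, $L+2$ from $x$. There
are at most $\Delta^2b(L+1)^2$ nonzero terms. The first and last factors are
independent of each other and do not involve $V_{u'}$ or $V_v$. By
Lemma~\ref{lem:apriori}(1),
\[
\E|G_\Lm(x,y;z)|^{1/6}\le q_L(\rho,\lm)\max_{v'}\E|G_{\Lm''}(v',y;z)|^{1/6}.
\]
Iteration, with Lemma~\ref{lem:apriori}(1) at the last step, yields $C,m'>0$
such that
\begin{equation}\label{eq:fm}
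\E|G_\Lm(x,y;z)|^{1/6}\le Ce^{-m'd(x,y)}
\end{equation}
for all finite $\Lm$, all $x,y\in\Lm$, and $\im z>0$.

Now let $x\ne y$. By the Cauchy--Schwarz inequality,
$\mu^\Lm_{xy}=f\mu^\Lm_{xx}$ with $\int f^2\,d\mu^\Lm_{xx}\le1$. By
Lemma~\ref{lem:apriori}(2), the spectrum of $H_{\Lm\setminus\{x\}}$ is almost
surely a $\mu^\Lm_{xx}$-null set. Off this set, the eigenvalue equation gives
\[
f(E)=-\sum_{u\in\Lm,\ u\sim x}G_{\Lm\setminus\{x\}}(y,u;E)\,T_{ux},
\]
and the right-hand side does not involve $V_x$. Lemma~\ref{lem:apriori}(2),
\eqref{eq:fm}, and Fatou's lemma therefore show that
$\E\int_I|f|^{1/6}d\mu^\Lm_{xx}\le C'|I|e^{-m'd(x,y)}$. By H\"older's inequality,
\[
|\mu^\Lm_{xy}|(I)\le\Bigl(\int_I|f|^{1/6}\,d\mu^\Lm_{xx}\Bigr)^{6/11}
\Bigl(\int f^2\,d\mu^\Lm_{xx}\Bigr)^{5/11}.
\]
Jensen's inequality now gives \eqref{eq:loc} for $\mu^\Lm_{xy}$, with $m=6m'/11$
and uniformly in $\Lm$. The total variation on an open set is lower
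semicontinuous under weak convergence, so we may let $\Lm\uparrow X$.
\end{proof}

In this terminology, the prediction of scaling theory takes the following form.
\begin{conj}[cf.~{\cite{AALR,RT,SWZ2}}]\label{conj:scaling}
If $X$ has exponents $(\alpha,\beta)$ with $\alpha\le\beta$, then the Anderson
model on $X$ is localized at all energies for every $\lm>0$.
\end{conj}
We shall prove it for $\alpha<\beta$ and generic $\rho$, in the strong sense of
\eqref{eq:loc}.

\section{Main results}
Conditions (A1) and (A2) are assumed only where they are mentioned. We work
with finite matrices in which some of the random potentials have been replaced
by absorption.

Fix $\gm>0$ and independent standard Cauchy variables $\{\xi_x\}_{x\in X}$. An
\emph{ensemble} is a triple $(\Lm,R,D)$, where $\Lm\subset X$ is finite,
$R\subset\Lm$, and $D\colon\Lm\to\C$ is a non-random function with $\im D<0$.
Functions on $\Lm$ are identified with diagonal matrices. The \emph{Green matrix}
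and the \emph{absorption} of the ensemble are
\[
G=\bigl(T_\Lm+D+\gm\xi\one_R-i\gm\one_{\Lm\setminus R}\bigr)^{-1},
\qquad \Gm=-\im D+\gm\one_{\Lm\setminus R}.
\]
The function $\Gm$ is positive and non-random, and $\|G\|\le(\min\Gm)^{-1}$.
Since $G^\tp=G$, the matrix $\im G=(G-G^*)/(2i)$ is real and symmetric. The
resolvent identity gives
\begin{equation}\label{eq:ward}
\im G=G^*\Gm G=G\Gm G^* .
\end{equation}
Thus $Y=\Gm^{1/2}G\Gm^{1/2}$ satisfies $Y^*Y=\im Y$, and so
\begin{equation}\label{eq:contr}
\|\Gm^{1/2}G\Gm^{1/2}\|\le1 .
\end{equation}

For $S\subset R$, let $G^S$ be the Green matrix of $(\Lm,R\setminus S,D)$. It does
not depend on $\{\xi_x\}_{x\in S}$. On $\ell^2(S)$ we define
\[
K=1+2i\gm\,\one_SG^S\one_S,\qquad
w=\operatorname{diag}\Bigl(\frac{\xi_x+i}{\xi_x-i}\Bigr)_{x\in S}.
\]
The diagonal entries of $w$ are independent and uniformly distributed on the
unit circle.
\begin{lem}\label{lem:krein}
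We have $\|K\|<1$ and
\begin{equation}\label{eq:krein}
G-G^S=2i\gm\,G^S\one_S(1-wK)^{-1}w\,\one_SG^S .
\end{equation}
\end{lem}
\begin{proof}
Put $g=\one_SG^S\one_S$. The absorption belonging to $G^S$ is $\Gm+\gm\one_S$.
By \eqref{eq:ward}, $\im g-\gm g^*g=\one_S(G^S)^*\Gm G^S\one_S$, which is
positive definite on $\ell^2(S)$. Since $K^*K=1-4\gm(\im g-\gm g^*g)$, the first
claim follows.

We have $G^{-1}=(G^S)^{-1}+Z$, where $Z=\gm(\xi+i)$ acts on $\ell^2(S)$. There
$Z^{-1}=(1-w^{-1})/(2i\gm)$, so $Z^{-1}+g=(K-w^{-1})/(2i\gm)$ is invertible. The
resolvent identity gives $G-G^S=-G^S\one_S(Z^{-1}+g)^{-1}\one_SG^S$, which is
\eqref{eq:krein}.
\end{proof}

Given $\theta\colon X\to\R$, let $J=T_\Lm\theta-\theta T_\Lm$. This matrix is real
and antisymmetric, and $\|J\|_\HS^2\le2\cE(\theta)$, where $\|\cdot\|_\HS$ is the
Hilbert--Schmidt norm. On real symmetric matrices, consider the quadratic form
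\[
Q(Y)=\tr(YJYJ^\tp)
=\frac12\sum_{x,y,u,v\in\Lm}J_{xy}J_{uv}(Y_{xu}Y_{yv}-Y_{xv}Y_{yu}).
\]
Up to normalization, $Q(Y)$ is the second exterior power of $Y$ evaluated on the
bivector $J$.
\begin{lem}\label{lem:Q}
\begin{enumerate}
\item For every ensemble,
\[
Q(\im G)=\sum_{x,y\in\Lm}\Gm_x\Gm_y|G_{xy}|^2(\theta(x)-\theta(y))^2 .
\]
\item If $u=a+ib$ with real vectors $a$ and $b$, then
\[
Q\bigl(\im(uu^\tp)\bigr)=-2(a^\tp Jb)^2\le0 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) Diagonal matrices commute with $\theta$, so $J=G^{-1}\theta-\theta G^{-1}$
and $GJG=\theta G-G\theta$. Using both expressions in \eqref{eq:ward}, we obtain
\[
Q(\im G)=\tr(G^*\Gm G\,J\,G\Gm G^*J^\tp)
=\|\Gm^{1/2}(\theta G-G\theta)\Gm^{1/2}\|_\HS^2 .
\]
(2) We have $\im(uu^\tp)=ab^\tp+ba^\tp$. Two of the four terms in the expansion
of $Q$ vanish because $a^\tp Ja=b^\tp Jb=0$. Each of the other two equals
$(a^\tp Jb)(b^\tp Ja)=-(a^\tp Jb)^2$.
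\end{proof}

The following inequality is the basis of everything else.
\begin{thm}\label{th:energy}
For every ensemble and every $\theta\colon X\to\R$,
\begin{equation}\label{eq:energy}
\frac12\,\E\sum_{x,y\in\Lm}\Gm_x\Gm_y|G_{xy}|^2(\theta(x)-\theta(y))^2
\le\gm^{-2}\cE(\theta).
\end{equation}
\end{thm}
\begin{proof}
Write $R=\{x_1,\dots,x_n\}$, and put $G_0=G$ and $G_k=G^{\{x_1,\dots,x_k\}}$.
These matrices are bounded by a non-random constant. Apply Lemma~\ref{lem:krein}
to the ensemble of $G_{k-1}$ with $S=\{x_k\}$. Now $w$ and $K$ are scalars, and
the symmetry of $G_k$ gives
\[
G_{k-1}-G_k=c\,uu^\tp,\qquad u=G_k\dl_{x_k},\quad c=\frac{2i\gm w}{1-wK}.
\]
Condition on $\xi_{x_{k+1}},\dots,\xi_{x_n}$. This fixes $G_k$, $u$, and $K$,
while $w$ remains uniform on the circle. Since $|K|<1$, the conditional mean of
$c$ is zero. In other words, $\{G_k\}$ is a reversed martingale whose increments
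have rank one.

The cross term in $Q(\im G_k+\im(c\,uu^\tp))$ therefore has mean zero. By
Lemma~\ref{lem:Q}(2), applied to the vector $\sqrt c\,u$,
\[
\E\,Q(\im G_{k-1})=\E\,Q(\im G_k)+\E\,Q\bigl(\im(c\,uu^\tp)\bigr)
\le\E\,Q(\im G_k).
\]
The matrix $G_n$ is non-random and its absorption exceeds $\gm$ everywhere, so
$\|\im G_n\|\le\gm^{-1}$. Hence
\[
\E\,Q(\im G)\le Q(\im G_n)\le\gm^{-2}\|J\|_\HS^2\le2\gm^{-2}\cE(\theta).
\]
Lemma~\ref{lem:Q}(1) turns this into \eqref{eq:energy}.
\end{proof}

\begin{remark}
By \eqref{eq:ward}, $\im G$ is the Gram matrix of the vectors
$z_x=\Gm^{1/2}G\dl_x$. If $J$ is supported on one edge $\{x,y\}$, then
$Q(\im G)=2J_{xy}^2(\|z_x\|^2\|z_y\|^2-\la z_x,z_y\ra^2)$. This is the type of
determinant studied in~\cite{Hi}, and its expectation is the subject of Minami's
estimate~\cite{Mi}. Theorem~\ref{th:energy} controls the cross terms between
different edges as well. Lemma~\ref{lem:Q}(1) is a form of the equivalence of
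the Kubo and Landauer formulas~\cite{FL}, and the identity $\E G=G_n$ is
Lloyd's~\cite{Ll}. Jensen's inequality along rank-one directions is familiar
from the theory of laminates~\cite{Mu}.
\end{remark}

A first consequence needs no regularity of the graph.
\begin{thm}\label{th:rec}
Suppose that $X$ is recurrent and that $\rho$ is a Cauchy convolution. Then, for
every $U$ and every $\lm>0$, the operator $H$ almost surely has no absolutely
continuous spectrum.
\end{thm}
\begin{proof}
Write $V_x=W_x+\varepsilon\xi_x$. By conditioning on $W$ and absorbing $\lm W$
into $U$, we may assume that $\lm V=\gm\xi$. Fix $o\in X$ and a function
$\theta$ with finite support $F$ and $\theta(o)=1$. Let $z=E+i\eta$ with
$\eta>0$, and let $\Lm\supset F$ be finite. For the ensemble
$(\Lm,\Lm,U-z-i\one_{\{o\}})$ we have $\Gm=\eta+\one_{\{o\}}$ and
\[
G_{oy}=\frac{G_\Lm(o,y;z)}{1-iG_\Lm(o,o;z)}.
\]
The denominator has real part at least $1$. In \eqref{eq:energy}, keep only the
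pairs $(o,y)$ and $(y,o)$ with $y\notin F$, and let $\Lm\uparrow X$. Fatou's lemma
and the identity $\eta\sum_y|G_X(o,y;z)|^2=\im G_X(o,o;z)$ give
\[
\E\,\frac{\im G_X(o,o;z)-\eta\sum_{y\in F}|G_X(o,y;z)|^2}{|1-iG_X(o,o;z)|^2}
\le\gm^{-2}\cE(\theta),
\]
where the integrand is non-negative. For each realization, the functions
$G_X(o,y;\cdot)$ have finite boundary values at almost every $E$. Integrating
over a bounded interval $I$ and letting $\eta\downarrow0$, we get
\[
\E\int_I\frac{\im G_X(o,o;E+i0)}{|1-iG_X(o,o;E+i0)|^2}\,dE
\le|I|\,\gm^{-2}\cE(\theta).
\]
By recurrence, the left-hand side is zero. Hence the density
$\pi^{-1}\im G_X(o,o;E+i0)$ of the absolutely continuous part of $\mu^X_{oo}$
vanishes almost surely. This holds for every $o\in X$.
\end{proof}

To obtain localization, we must turn a small conductance into exponential
decay. Lemma~\ref{lem:criterion} cannot do this directly, because the factor
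$b(L+1)^2$ overwhelms the decay of the capacity. We need a decoupling estimate
whose constant does not depend on the size of the separating set.
Hilbert--Schmidt norms were used for decoupling in the continuum
in~\cite{AENSS}. Below, $\E_S$ denotes integration over $\{\xi_x\}_{x\in S}$.
\begin{lem}\label{lem:decouple}
There is an absolute constant $c_0$ such that, for every ensemble, every
$S\subset R$, and every non-random matrix $P$ and vector $\psi$,
\[
\E_S\|P(G-G^S)\psi\|^{1/2}
\le c_0\bigl(\gm\,\|PG^S\one_S\|_\HS\,\|\one_SG^S\psi\|\bigr)^{1/2}.
\]
\end{lem}
\begin{proof}
Let $Z$ be a matrix with $\|Z\|<1$, and let $\sigma$ be uniform on the unit
circle. We begin with Kolmogorov's classical argument. For a vector $a\ne0$, the
function $h(\zeta)=\la a,(1-\zeta Z)^{-1}a\ra$ is holomorphic with positive real
part near the closed unit disk. Thus $|h|^{1/2}\le\sqrt2\re h^{1/2}$, and the
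mean value property gives $\E|h(\sigma)|^{1/2}\le\sqrt2\|a\|$. By polarization
and homogeneity,
\[
\E|\la a,(1-\sigma Z)^{-1}b\ra|^{1/2}\le4\sqrt2\,(\|a\|\|b\|)^{1/2}
\]
for all vectors $a$ and $b$.

Take $a=B^*g$, where $B$ is a matrix and $g$ is an independent standard complex
Gaussian vector. We have $\E\|B^*g\|^{1/2}\le\|B\|_\HS^{1/2}$. For every vector
$v$, we also have $\E|\la g,v\ra|^{1/2}=c\|v\|^{1/2}$ with an absolute constant
$c>0$. Therefore
\begin{equation}\label{eq:kolm}
\E\|B(1-\sigma Z)^{-1}b\|^{1/2}\le4\sqrt2\,c^{-1}(\|B\|_\HS\|b\|)^{1/2}.
\end{equation}
In \eqref{eq:krein} we may replace $w$ by $\sigma w$, with $\sigma$ independent,
because the law is unchanged. For fixed $w$, apply \eqref{eq:kolm} with $Z=wK$,
$B=PG^S\one_S$, and $b=w\one_SG^S\psi$. Since $w$ is unitary, the lemma follows.
\end{proof}

\begin{prop}\label{prop:decay}
Assume \textup{(A1)} and put $\kappa=1+\Delta/\gm$. Suppose that an integer
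$r\ge1$ satisfies
\begin{equation}\label{eq:r}
\sup_{x\in X}\Cp(x,r)\le\gm^2\bigl(e(1+c_0)N\kappa\bigr)^{-4}.
\end{equation}
Then, for every ensemble with $R=\Lm$ and all distinct $x,y\in\Lm$,
\begin{equation}\label{eq:decay}
\E|\gm G_{xy}|^{1/6}\le c_1e^{-d(x,y)/(9r)},
\end{equation}
where $c_1$ is an absolute constant.
\end{prop}
\begin{proof}
Fix $y\in X$. For $x\in X$, define
\[
\tau(x)=\sup\E\|\one_{B(x,r)}\Gm^{1/2}G\Gm^{1/2}\dl_y\|^{1/2},
\]
where the supremum is over all ensembles $(\Lm,R,D)$ with $y\in\Lm$. Here $R$ is
arbitrary, and $x$ need not belong to $\Lm$. By \eqref{eq:contr}, $\tau\le1$. We
claim that
\begin{equation}\label{eq:step}
\tau(x)\le e^{-1}\max_{x'\in B(x,3r)}\tau(x')\qquad\text{if }d(x,y)>3r.
\end{equation}

Take such an $x$ and an ensemble. Put $P=\one_{B(x,r)}\Gm^{1/2}$,
$\psi=\Gm^{1/2}\dl_y$, and
\[
\Lm_1=\Lm\cap B(x,2r),\quad\Lm_2=\Lm\setminus\Lm_1,\quad
S=\{u\in\Lm\mid 2r\le d(x,u)\le2r+1\}.
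\]
Let $\hat G=G^{S\cap R}$. Its absorption $\hat\Gm$ exceeds $\gm$ on $S$. Off $S$,
and in particular on $B(x,r)$ and at $y$, it agrees with $\Gm$. By
\eqref{eq:contr}, $\|\one_S\hat G\one_S\|\le\gm^{-1}$.

Restrict the ensemble of $\hat G$ to $\Lm_1$ and to $\Lm_2$. The resulting Green
matrices $G'$ and $G''$ are independent. Put $G^\circ=G'\oplus G''$ and
\[
t_1=\|PG^\circ\one_S\|_\HS,\qquad t_2=\|\one_SG^\circ\psi\|.
\]
Then $t_1$ depends only on $G'$ and $t_2$ only on $G''$. The matrix
$T^\partial=T_\Lm-T_{\Lm_1}\oplus T_{\Lm_2}$ satisfies
$T^\partial=\one_ST^\partial\one_S$ and $\|T^\partial\|\le\Delta$, and
\[
\hat G=G^\circ-G^\circ T^\partial\hat G=G^\circ-\hat GT^\partial G^\circ .
\]
Since $PG^\circ\psi=0$, these identities imply
\[
\|P\hat G\one_S\|_\HS\le\kappa t_1,\quad
\|\one_S\hat G\psi\|\le\kappa t_2,\quad
\|P\hat G\psi\|\le\Delta\kappa t_1t_2\le\gm\kappa^2t_1t_2 .
\]
We apply Lemma~\ref{lem:decouple} to $S\cap R$ and then use the independence of
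$t_1$ and $t_2$. This gives
\begin{equation}\label{eq:product}
\E\|PG\psi\|^{1/2}\le(1+c_0)\kappa\,
\E\bigl[(\gm t_1^2)^{1/4}\bigr]\,\E\bigl[(\gm t_2^2)^{1/4}\bigr].
\end{equation}

Any function $\theta$ admissible for $\Cp(x,r)$ equals $1$ on $B(x,r)$ and
vanishes on $S$. Hence
\[
\gm t_1^2\le\frac12\sum_{u,v\in\Lm_1}\hat\Gm_u\hat\Gm_v|G'_{uv}|^2
(\theta(u)-\theta(v))^2 .
\]
By Theorem~\ref{th:energy} and Jensen's inequality,
\[
\E\bigl[(\gm t_1^2)^{1/4}\bigr]\le\bigl(\gm^{-2}\Cp(x,r)\bigr)^{1/4}.
\]
By (A1), $S$ is covered by at most $N$ balls $B(x_j,r)$ with $x_j\in B(x,3r)$.
Since $G''$ is itself the Green matrix of an ensemble containing $y$,
\[
\E\bigl[(\gm t_2^2)^{1/4}\bigr]
\le\sum_j\E\|\one_{B(x_j,r)}\hat\Gm^{1/2}G''\hat\Gm^{1/2}\dl_y\|^{1/2}
\le\sum_j\tau(x_j).
\]
Inserting these two bounds in \eqref{eq:product} and using \eqref{eq:r}, we
obtain \eqref{eq:step}. By induction, $\tau(x)\le e^{-n}$ whenever $d(x,y)>3rn$.
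Therefore
\begin{equation}\label{eq:tau}
\tau(x)\le e^{1-d(x,y)/(3r)} .
\end{equation}

It remains to remove the weights $\Gm$. Let $R=\Lm$, and let $x,y\in\Lm$ be
distinct. Let $G^{(1)}$ and $G^{(2)}$ be the Green matrices obtained by replacing
$D$ with $D-i\gm\one_{\{x\}}$ and $D-i\gm\one_{\{x,y\}}$, respectively. Two
rank-one resolvent identities give
\[
\gm G_{xy}=(1-i\gm G_{xx})\,(1-i\gm G^{(1)}_{yy})\,\gm G^{(2)}_{xy}.
\]
By the Schur complement formula, $\gm G_{xx}=(\xi_x+\zeta)^{-1}$ with $\zeta$
independent of $\xi_x$. As $\xi_x$ has a bounded density,
$\E|1-i\gm G_{xx}|^{1/2}$ is at most an absolute constant. The same holds for the
second factor. The absorption of $G^{(2)}$ exceeds $\gm$ at $x$ and $y$, so
$\E|\gm G^{(2)}_{xy}|^{1/2}\le\tau(x)$. H\"older's inequality and \eqref{eq:tau}
now give \eqref{eq:decay}.
\end{proof}

We can now state and prove the main theorem.
\begin{thm}\label{th:main}
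Assume \textup{(A1)} and \textup{(A2)}, and let $M>0$.
\begin{enumerate}
\item For every $\lm_0>0$ there is an open dense set $\cO(\lm_0)\subset\cD_M$
such that $H$ is completely localized for all $\rho\in\cO(\lm_0)$, all
$\lm\ge\lm_0$, and all $U$.
\item There is a dense $G_\dl$ set $\cO\subset\cD_M$ such that $H$ is completely
localized for all $\rho\in\cO$, all $\lm>0$, and all $U$.
\end{enumerate}
These sets contain every Cauchy convolution in $\cD_M$.
\end{thm}
By Example~\ref{ex:exponents}, this proves Conjecture~\ref{conj:scaling} for
$\alpha<\beta$ and $\rho\in\cO$. In particular, it applies to the Sierpinski
carpet graph of Example~\ref{ex:carpet}. Every Cauchy convolution is bounded, so
all of them are covered.
\begin{proof}[Proof of Theorem~\ref{th:main}]
With $q_L$ as in \eqref{eq:q}, define
\[
\cO(\lm_0)=\bigcup_{L\ge1}\Bigl\{\rho\in\cD_M\Bigm|
\sup_{\lm\ge\lm_0}q_L(\rho,\lm)<1\Bigr\}.
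\]
By Lemma~\ref{lem:criterion}, $H$ is completely localized when
$\rho\in\cO(\lm_0)$ and $\lm\ge\lm_0$.

We first show that $\cO(\lm_0)$ is open. Potentials with densities
$\rho,\rho'\in\cD_M$ can be coupled so that they agree on $B(x,L)$ outside an
event of probability at most $b(L)\|\rho-\rho'\|_{L^1}$. On that event we use the
Cauchy--Schwarz inequality and Lemma~\ref{lem:apriori}(1) with $s=1/3$. For
$\lm\ge\lm_0$ this gives
\[
|a_L(\rho,\lm)-a_L(\rho',\lm)|
\le\bigl(C_{1/3}(M/\lm_0)^{1/3}\,b(L)\,\|\rho-\rho'\|_{L^1}\bigr)^{1/2}.
\]
Thus $\sup_{\lm\ge\lm_0}q_L(\cdot,\lm)$ is continuous on $\cD_M$ for each $L$.

Next, let $\rho\in\cD_M$ be the density of $W+\varepsilon\xi$. Put
$\gm=\lm_0\varepsilon$, and use (A2) to choose $r$ satisfying \eqref{eq:r}. For
$\lm\ge\lm_0$, the variable $\lm V_x$ has the law of
\[
\lm W_x+(\lm-\lm_0)\varepsilon\xi_x'+\gm\xi_x,
\]
where $\xi'$ is a further independent family of standard Cauchy variables. Given
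$W$ and $\xi'$, the matrix $(H_\Lm-z)^{-1}$ is the Green matrix of an ensemble
with $R=\Lm$. Proposition~\ref{prop:decay} gives
\[
\sup_{\lm\ge\lm_0}a_L(\rho,\lm)\le c_1\gm^{-1/6}e^{-L/(9r)} .
\]
Since $b(L)$ grows at most polynomially, $\sup_{\lm\ge\lm_0}q_L(\rho,\lm)\to0$ as
$L\to\infty$. So $\cO(\lm_0)$ contains all the Cauchy convolutions in $\cD_M$,
and is therefore dense. This proves (1). For (2), take
$\cO=\bigcap_{k\ge1}\cO(1/k)$ and apply Baire's theorem.
\end{proof}

\section{Concluding remarks}
\begin{enumerate}
\item The proof is quantitative. Suppose that $X$ has exponents $(\alpha,\beta)$
with $\alpha<\beta$, and that $\lm V$ contains an independent Cauchy summand of
width $\gm\le1$. Then \eqref{eq:r} holds for some
$r\le C\gm^{-6/(\beta-\alpha)}$, so the decay length in \eqref{eq:decay} is at
most polynomial in $1/\gm$. No attempt was made to optimize the exponent.
\item Heavy tails are not needed for the conclusion. Compactly supported
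densities are dense in $\cD_M$, hence also in the open set $\cO(\lm_0)$. However,
the argument does not decide whether a prescribed density that is not a Cauchy
convolution, such as the uniform or the Gaussian one, belongs to $\cO$. For those
densities we leave Conjecture~\ref{conj:scaling} open at small $\lm$.
\item A graph with $\alpha=\beta$ is recurrent: average the minimizers for
$\Cp(o,2^k)$ over $1\le k\le n$ to get a function of energy $O(1/n)$.
Theorem~\ref{th:rec} therefore applies. Condition (A2) fails, however, and our
argument does not exclude singular continuous spectrum in this case.
\item The assumption that $T$ is real is essential to the method. It makes the
martingale increments of the form $uu^\tp$, which is the source of the sign in
Lemma~\ref{lem:Q}(2). Nothing is claimed in the presence of a magnetic field.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AALR} E.~Abrahams, P.~W.~Anderson, D.~C.~Licciardello, and
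T.~V.~Ramakrishnan, Scaling theory of localization: absence of quantum diffusion
in two dimensions, \emph{Phys. Rev. Lett.} \textbf{42} (1979), 673--676.
\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.~H.~Schenker, and G.~Stolz,
Moment analysis for localization in random Schr\"odinger operators,
\emph{Invent. Math.} \textbf{163} (2006), 343--413.
\bibitem{AM} M.~Aizenman and S.~Molchanov, Localization at large disorder and at
extreme energies: an elementary derivation, \emph{Comm. Math. Phys.}
\textbf{157} (1993), 245--278.
\bibitem{ASFH} M.~Aizenman, J.~H.~Schenker, R.~M.~Friedrich, and D.~Hundertmark,
Finite-volume fractional-moment criteria for Anderson localization,
\emph{Comm. Math. Phys.} \textbf{224} (2001), 219--253.
\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Random Operators}, Grad. Stud.
Math. 168, Amer. Math. Soc., 2015.
\bibitem{BB} M.~T.~Barlow and R.~F.~Bass, Random walks on graphical Sierpinski
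carpets, in \emph{Random Walks and Discrete Potential Theory}, Cambridge Univ.
Press, 1999, 26--55.
\bibitem{BL} P.~Bougerol and J.~Lacroix, \emph{Products of Random Matrices with
Applications to Schr\"odinger Operators}, Birkh\"auser, 1985.
\bibitem{FL} D.~S.~Fisher and P.~A.~Lee, Relation between conductivity and
transmission matrix, \emph{Phys. Rev. B} \textbf{23} (1981), 6851--6854.
\bibitem{GT} A.~Grigor'yan and A.~Telcs, Harnack inequalities and sub-Gaussian
estimates for random walks, \emph{Math. Ann.} \textbf{324} (2002), 521--556.
\bibitem{Hi} M.~Hino, Some properties of energy measures on Sierpinski gasket
type fractals, \emph{J. Fractal Geom.} \textbf{3} (2016), 245--263.
\bibitem{Ll} P.~Lloyd, Exactly solvable model of electronic states in a
three-dimensional disordered Hamiltonian: non-existence of localized states,
\emph{J. Phys. C} \textbf{2} (1969), 1717--1725.
\bibitem{Mi} N.~Minami, Local fluctuation of the spectrum of a multidimensional
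Anderson tight binding model, \emph{Comm. Math. Phys.} \textbf{177} (1996),
709--725.
\bibitem{Mu} S.~M\"uller, Variational models for microstructure and phase
transitions, in Lecture Notes in Math. 1713, Springer, 1999, 85--210.
\bibitem{OA1} OpenAI, Pure-point spectrum for the two-dimensional Anderson model
at every positive disorder, preprint, 2026, \texttt{github.com/openai/math}.
\bibitem{OA2} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson
models in dimensions at least three, preprint, 2026,
\texttt{github.com/openai/math}.
\bibitem{RT} R.~Rammal and G.~Toulouse, Random walks on fractal structures and
percolation clusters, \emph{J. Physique Lett.} \textbf{44} (1983), L13--L22.
\bibitem{SWZ1} L.~Shou, W.~Wang, and S.~Zhang, Spectrum and Lifshitz tails for
the Anderson model on the Sierpinski gasket graph, arXiv:2412.13583.
\bibitem{SWZ2} L.~Shou, W.~Wang, and S.~Zhang, Edge localization and Lifshitz
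tails for graphs with Ahlfors regular volume growth, arXiv:2604.01584.
\bibitem{SW} B.~Simon and T.~Wolff, Singular continuous spectrum under rank one
perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl.
Math.} \textbf{39} (1986), 75--90.
\bibitem{Ta} M.~Tautenhahn, Localization criteria for Anderson models on locally
finite graphs, arXiv:1008.4503.
\end{thebibliography}

\end{document}
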